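\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\bj}{\mathbf j}
\newcommand{\bt}{\mathbf t}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}

\title{Grain boundaries as nonlocalized modulations of stripes: Nonlinear stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

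\begin{abstract}
Using the modulated perturbation equations of Johnson, Noble, Rodrigues and Zumbrun for the nonlinear step, we prove that small-angle grain boundaries of the Swift--Hohenberg equation are spectrally and nonlinearly stable on the whole plane. Localized perturbations decay like $t^{-3/4}$. The result is unconditional near onset, and holds at any amplitude under spectral conditions on the straight stripes alone. The central step is a lower bound for the second variation on modulational data that survives as the Floquet exponent along the boundary tends to zero.
\end{abstract}

\maketitle

\section{Introduction}

Stripe patterns in large planar systems typically form patches of different orientations, joined along lines called grain boundaries; see \cite{CN,EINP,LS} and the references there. The standard model is the Swift--Hohenberg equation
\begin{equation}\label{sh}
u_t=-(1+\Delta)^2u+f(u),\qquad (x,y)\in\R^2,
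\end{equation}
classically with $f(u)=ru-u^3$. The stability of a grain boundary is delicate for two reasons. As for any periodic pattern, the essential spectrum reaches the origin. Moreover, a stationary symmetric grain boundary selects stripes at the threshold of the zigzag instability \cite{HS2,LS}, where transverse phase diffusion vanishes.

For patterns without defects the first difficulty was overcome by Schneider \cite{S} on the line, and by Uecker \cite{U} for planar stripes in the interior of the stability region found by Mielke \cite{M}. Chowdhary, Haberle, Ofori-Atta and Wu \cite{CHOW} treated straight stripes at the zigzag threshold. On the line, Johnson and Zumbrun \cite{JZ} gave an approach through phase modulation, which Johnson, Noble, Rodrigues and Zumbrun \cite{JNRZ} extended to phases that are not localized. See also \cite{SSSU}, and \cite{AR,ACR} for recent results on large modulations and on pattern-forming fronts.

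For grain boundaries the rigorous theory has concentrated on existence. Near onset, Haragus and Scheel constructed small-angle ``knees'' \cite{HS1}. Finite angles were obtained in \cite{HS2,SW}, and walls between convection rolls in \cite{HI}. Lloyd and Scheel \cite{LS} continued grain boundaries numerically. We know of no earlier proof that any of these solutions is stable on the plane, either spectrally or nonlinearly.

Formal asymptotics suggest stability at small angles. For a slow modulation $U(kx+\varphi)$ of zigzag-critical stripes, the energy is to leading order that of a smectic,
\begin{equation}\label{smectic}
\frac12\int B_0\big(k\varphi_x+\tfrac12\varphi_y^2\big)^2+K_0\varphi_{yy}^2 .
\end{equation}
Up to boundary terms this is the integral of a perfect square, which vanishes on folds with $\varphi_y=\alpha\tanh(\mu\alpha y)$; see \cite{EINP,JK,SK}. However, the second variation at a fold degenerates for long waves along it. The terms neglected in \eqref{smectic}, however small, could therefore change its sign.

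We show that they do not: \emph{small-angle grain boundaries between stable zigzag-critical stripes are asymptotically stable under localized two-dimensional perturbations.}

\medskip
Let $\T=\R/2\pi\mathbb Z$, and let $\la\cdot,\cdot\ra$ be the inner product of $L^2(\T)$. We assume:
\begin{enumerate}
\item[(H1)] $f\in C^\infty(\R)$.
\item[(H2)] For some $k>0$ there is an even, nonconstant $U\in C^\infty(\T)$ with $A^2U=f(U)$, where $A:=1+k^2\partial_\theta^2$.
\end{enumerate}
Thus $U(kx)$ is a stationary stripe pattern. Up to sign, the Floquet operators of its linearization are the self-adjoint operators on $L^2(\T)$
\[
H(\sigma,\eta):=\big(1+k^2(\partial_\theta+i\sigma)^2-\eta^2\big)^2-f'(U),\qquad |\sigma|\le\tfrac12,\quad \eta\in\R .
\]
Our spectral conditions are:
\begin{enumerate}
\item[(D1)] The kernel of $H(0,0)$ is spanned by $U'$.
\item[(D2)] $H(\sigma,\eta)\ge c(\sigma^2+\eta^4)$ for some $c>0$.
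\item[(D3)] $\la AU',U'\ra=0$.
\end{enumerate}
Condition (D3) defines the zigzag threshold. It says that the mean energy of the stripes is critical with respect to $k$. Nothing is assumed about the grain boundary itself.

\begin{theorem}\label{main}
Assume (H1)--(H2) and (D1)--(D3). There are $\mu,\alpha_0>0$ such that for $0<\alpha<\alpha_0$ and $k_1:=\sqrt{k^2-\alpha^2}$, equation \eqref{sh} has a smooth stationary solution $\bar u$, even in $y$ and $2\pi/k_1$-periodic in $x$, of the form
\begin{equation}\label{gb}
\bar u=U(k_1x+h(y))+O(\alpha^2e^{-\mu\alpha|y|}),\qquad
h'(y)=\alpha\tanh(\mu\alpha y)+O(\alpha^2e^{-\mu\alpha|y|}).
\end{equation}
The operator $L:=-(1+\Delta)^2+f'(\bar u)$ on $L^2(\R^2)$ has its spectrum in $(-\infty,0]$.

Moreover, there are $\varepsilon,C>0$, depending on $\alpha$, such that if $E_0:=\|u_0-\bar u\|_{L^1\cap L^\infty(\R^2)}\le\varepsilon$, then the solution $u$ of \eqref{sh} with initial value $u_0$ is global and
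\begin{equation}\label{decay}
\|u(t)-\bar u\|_{L^p(\R^2)}\le CE_0(1+t)^{-\frac34(1-1/p)},\qquad 2\le p\le\infty,\quad t\ge0 .
\end{equation}
For $t\ge1$ there is a phase $\psi(x,y,t)$ such that
\begin{equation}\label{moddecay}
\|u(x-\psi,y,t)-\bar u(x,y)\|_{L^2(\R^2)}+\|\nabla\psi(t)\|_{L^2(\R^2)}\le CE_0(1+t)^{-5/8}.
\end{equation}
\end{theorem}

\begin{theorem}\label{onset}
For $f(u)=ru-u^3$ and every sufficiently small $r>0$, there exist $k$ and $U$ satisfying (H2) and (D1)--(D3). In particular the conclusions of Theorem \ref{main} hold for the cubic equation near onset.
\end{theorem}

\begin{remark}
By \eqref{gb}, $\bar u$ joins stripes with wave vectors $(k_1,\pm\alpha)$. Near onset, existence of such solutions is due to \cite{HS1}, and the spectral stability region of the stripes to \cite{M}. We include proofs because we need quantitative forms of both. The new part is the stability of $\bar u$. The rates \eqref{decay} are those of the equation $\varphi_t=\varphi_{xx}-\varphi_{yyyy}$, which models the straight stripes.
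\end{remark}

As in \cite{JNRZ}, the linear response to a modulation $\phi\,\bar u_x$ is governed by the gradient of $\phi$, so that $\phi$ itself need not be localized. Modulations appear three times. First, $\bar u$ is a modulation with unbounded phase $h$, and we construct it by solving for $h'$. Second, translation across the boundary acts on the stripes as a modulation with different limits at $y=\pm\infty$ and integrable derivative, which is the type of data studied in \cite{JNRZ}. Writing the second variation in terms of phase gradients lets us subtract this mode exactly. What remains is a small perturbation of the linearized square in \eqref{smectic}, uniformly in the Floquet exponent. Third, we use the modulated perturbation equations of \cite{JZ,JNRZ}, in which the nonlinearity sees only derivatives of the phase.

Sections \ref{s:lin}--\ref{s:stab} use only the smoothness and periodicity of $\bar u$ and the inequalities of Proposition \ref{coercive}. We prove those inequalities for small angles only. Large angles, and perturbations that are merely bounded, are not treated here.

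\section{Preliminaries}\label{s:prelim}

Unlabeled norms are $L^2$ norms, and $\Pi$ is the orthogonal projection of $L^2(\T)$ onto $\{U'\}^\perp$. Through Section \ref{s:mod}, constants are independent of $\alpha$ unless we say otherwise.

Put $S:=2ik^2\sigma\partial_\theta-k^2\sigma^2-\eta^2$, so that $H(\sigma,\eta)=(A+S)^2-f'(U)$. Both $AU'$ and $AU''$ are orthogonal to $U'$, by (D3) and by parity. Since $H(0,0)U'=0$,
\begin{equation}\label{HU}
H(\sigma,\eta)U'=(2A+S)SU',\qquad
\la H(\sigma,\eta)U',U'\ra=4k^4\sigma^2\|U''\|^2+(k^2\sigma^2+\eta^2)^2\|U'\|^2 .
\end{equation}

\begin{lemma}\label{flat}
If $V=\phi U'+w$ with $\phi\in\mathbb C$ and $w\perp U'$, then
\[
\la H(\sigma,\eta)V,V\ra\gtrsim(\sigma^2+\eta^4)|\phi|^2+\|w\|_{H^2}^2+\eta^4\|w\|^2 .
\]
\end{lemma}

\begin{proof}
Write $H=H(\sigma,\eta)$. The first and last terms are controlled by (D2). By \eqref{HU} and the triangle inequality for the nonnegative form of $H$, we then have $\la Hw,w\ra\lesssim\la HV,V\ra$. Next, $\la Hw,w\ra\gtrsim\|w\|^2$, by (D1) for $(\sigma,\eta)$ near $0$ and by (D2) elsewhere. Finally $\|w\|_{H^2}^2\lesssim\la Hw,w\ra+(1+\eta^4)\|w\|^2$.
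\end{proof}

Let $G(\eta)$ be the inverse of $\Pi H(0,\eta)$ on $\{U'\}^\perp$. It preserves parity in $\theta$. Define
\begin{align*}
K(\eta)&:=\|U'\|^2-4\la G(\eta)AU',AU'\ra,\\
B(\eta)&:=4\|U''\|^2-4\la(2A-\eta^2)G(\eta)(2A-\eta^2)U'',U''\ra,
\end{align*}
and set $K_0:=K(0)$, $B_0:=B(0)=4\|U''\|^2-16\la G(0)AU'',AU''\ra$.

\begin{lemma}\label{symbols}
We have $\inf_\R K>0$ and $B_0>0$. On a strip about the real axis, the functions $K$, $1/K$, $B$ and the operators
\[
\eta^{j}\partial_\theta^{l}\,G(\eta)\Pi\,\eta^{j'}\partial_\theta^{l'}\quad\text{on }H^6(\T),\qquad j+l\le2,\quad j'+l'\le2,
\]
are holomorphic and bounded.
\end{lemma}

\begin{proof}
By \eqref{HU}, the minimum of $\la H(\sigma,\eta)(U'+w),U'+w\ra$ over $w\perp U'$ equals $\eta^4K(\eta)$ if $\sigma=0$, and $k^4B_0\sigma^2+O(|\sigma|^3)$ if $\eta=0$. Positivity thus follows from Lemma \ref{flat}. That lemma and the Lax--Milgram theorem bound the operators on $L^2(\T)$ for real $\eta$. Differentiating the equation in $\theta$ gives the bound on $H^6(\T)$, and a Neumann series extends it to a strip. The claims for $K$, $1/K$ and $B$ follow, on a narrower strip if necessary.
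\end{proof}

We fix
\[
\mu:=\tfrac12\sqrt{B_0/K_0},\qquad P_0(Y):=\tanh\mu Y,\qquad \omega(Y):=\sech\mu Y .
\]
Then $1-P_0^2=\omega^2$, $P_0'=\mu\omega^2$ and $P_0''=-2\mu P_0P_0'$. Let $H^j_\mu$ be the space with norm $\|g/\omega\|_{H^j(\R)}$. For a symbol $\Gamma$ in Lemma \ref{symbols}, write $\Gamma_\alpha:=\Gamma(-i\alpha\partial_Y)$. Shifting the Fourier variable by $\pm i\mu$ and using Cauchy's estimate gives, for small $\alpha$,
\begin{equation}\label{mult}
\|\Gamma_\alpha\|_{H^j_\mu\to H^j_\mu}\lesssim1,\qquad
\|\Gamma_\alpha-\Gamma(0)\|_{H^{j+1}_\mu\to H^j_\mu}\lesssim\alpha .
\end{equation}
This way of handling a long-wave limit is in the spirit of Friesecke and Pego \cite{FP}.

\section{Construction of the grain boundary}\label{s:exist}

We look for
\[
\bar u=W(\theta,Y),\qquad \theta=k_1x+h(y),\qquad Y=\alpha y,\qquad h(y)=\int_0^{\alpha y}P(Y)\,dY ,
\]
where $W=U+\alpha^2W_1$ and $W_1(\cdot,Y)\perp U'$ for every $Y$. With $T:=\partial_Y+P\partial_\theta$, the operator $1+\Delta$ becomes
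\[
\cD:=1+k_1^2\partial_\theta^2+\alpha^2T^2=A+\alpha^2M,\qquad
M:=\partial_Y^2+2P\partial_Y\partial_\theta+P'\partial_\theta+(P^2-1)\partial_\theta^2 .
\]
The equation to solve is $\cD^2W=f(W)$, which involves $h$ only through $P$. We set
\[
z:=W_\theta,\qquad m(Y):=\alpha^{-2}\la\cD z,z\ra,\qquad W_1^0:=-2G(0)\big[(P_0^2-1)AU''+P_0'AU'\big].
\]

\begin{proposition}\label{exist}
For small $\alpha$ there is a real solution, with $P$ odd and $W_1$ even in $Y$, such that
\begin{equation}\label{profile}
\|P-P_0\|_{H^8_\mu}+\|W_1-W_1^0\|_{H^6_\mu(\R;H^6(\T))}+\|m-\tfrac14B_0\omega^2\|_{H^6_\mu}\lesssim\alpha .
\end{equation}
\end{proposition}

\begin{proof}
Let $\cX:=H^7_\mu(\R;H^6(\T))$, which is an algebra. Let $\cX^2$ consist of the functions whose derivatives $(\alpha\partial_Y)^j\partial_\theta^l$, $j+l\le2$, lie in $\cX$. Let $\cX^{-2}$ consist of sums of such derivatives of elements of $\cX$, with the quotient norm. By Lemma \ref{symbols}, $G_\alpha\Pi:\cX^{-2}\to\cX^2$ is bounded uniformly in $\alpha$.

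We take $P-P_0\in H^8_\mu$ odd and $W_1\in\cX^2$ even, both in bounded sets. In this proof $O(\alpha)$ denotes a map of $(P,W_1)$ whose $C^1$ norm on such sets is $O(\alpha)$. Put $A_\alpha:=A+\alpha^2\partial_Y^2$. Since $P$ and $P'$ are multipliers on $\cX$, the difference $\cD-A_\alpha$ is $O(\alpha)$ as an operator $\cX^2\to\cX$ and $\cX\to\cX^{-2}$.

\emph{(i) (The projected equation.)} We have $\cD W=AU+\alpha^2X$, where
\[
X:=\cD W_1+MU\in\cX,\qquad MU=(P^2-1)U''+P'U' .
\]
Hence
\[
\alpha^{-2}\big(\cD^2W-f(W)\big)=\big(A_\alpha^2-f'(U)\big)W_1+2AMU+\alpha^2\partial_Y^2MU+O(\alpha)\quad\text{in }\cX^{-2}.
\]
The term $\Pi\alpha^2\partial_Y^2MU=\alpha(\alpha\partial_Y)(P^2)'U''$ is also $O(\alpha)$. By the contraction principle, $\Pi(\cD^2W-f(W))=0$ has a solution $W_1$, of class $C^1$ in $P$, with
\begin{equation}\label{W1}
W_1=-2G_\alpha\big[(P^2-1)AU''+P'AU'\big]+O(\alpha)\quad\text{in }\cX^2 .
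\end{equation}

\emph{(ii) (The flux.)} We have $\la f(W),z\ra=0$ and $\la\cD W,\cD z\ra=0$, because both integrands are $\theta$-derivatives. Also $\la T^2a,z\ra-\la a,T^2z\ra=\partial_Y(\la Ta,z\ra-\la a,Tz\ra)$ for any $a$. Taking $a=\cD W$ gives
\[
\la\cD^2W-f(W),z\ra=\alpha^4J',\qquad
J:=\la X_Y,z\ra-\la\cD W,\partial_\theta\partial_YW_1\ra+2Pm .
\]
The function $J$ is odd. If $J=0$, the residual is a multiple of $U'$ that is orthogonal to $z$, so it vanishes.

By (D3), $m=\la AU',\partial_\theta W_1\ra-\la X,z_\theta\ra$. In $H^6_\mu$ the term $\alpha^2\partial_Y^2\la W_1,U''\ra$ is $O(\alpha)$, while $\partial_Y^2\la W_1,U'\ra=0$. Therefore, in $H^6_\mu$,
\begin{align*}
m&=-2\la W_1,AU''\ra-(P^2-1)\|U''\|^2+O(\alpha),\\
J&=\|U'\|^2P''+2\partial_Y\la W_1,AU'\ra+2Pm+O(\alpha).
\end{align*}
Inserting \eqref{W1}, and using parity in $\theta$ and \eqref{mult}, we find
\[
m=\tfrac14B_0(1-P^2)+O(\alpha),\qquad J=K_\alpha P''-\tfrac12B_0P(P^2-1)+O(\alpha).
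\]

\emph{(iii) (The reduced equation.)} Apply $K_\alpha^{-1}$ and use \eqref{mult} on $P(P^2-1)\in H^8_\mu$. Then $J=0$ becomes
\[
P''-2\mu^2P(P^2-1)=O(\alpha)\quad\text{in }H^6_\mu .
\]
The left side vanishes at $P_0$. Its linearization there is $\partial_Y^2-4\mu^2+6\mu^2\omega^2$, a Fredholm operator $H^8_\mu\to H^6_\mu$ whose restriction to odd functions has index zero. Its kernel is spanned by the even function $P_0'$, so this restriction is invertible. The contraction principle gives $P=P_0+O(\alpha)$, and \eqref{profile} follows from \eqref{W1} and \eqref{mult}.
\end{proof}

This proves \eqref{gb}. By elliptic regularity $\bar u$ is smooth, with bounded derivatives of all orders. We also note from \eqref{profile} that
\begin{equation}\label{coef}
z-U',\quad \cD z-AU',\quad f'(W)-f'(U),\quad\text{and their first derivatives, are }O(\alpha^2\omega).
\end{equation}

\section{Linear behavior for modulational data}\label{s:mod}

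Under the Bloch representation in $x$,
\begin{equation}\label{bloch}
V(x,y)=\int_{-1/2}^{1/2}e^{i\sigma k_1x}\,V_\sigma(k_1x+h(y),\alpha y)\,d\sigma,
\end{equation}
the norm $\|V\|^2$ is a constant multiple of $\int\|V_\sigma\|^2d\sigma$. The operator $L$ acts on $V_\sigma$ as the self-adjoint operator
\[
L_\sigma:=-\cD_\sigma^2+f'(W),\qquad \cD_\sigma:=\cD+k_1^2(2i\sigma\partial_\theta-\sigma^2),
\]
on $L^2(\T\times\R)$. Let $Q_\sigma(V):=\iint|\cD_\sigma V|^2-f'(W)|V|^2$. Every $V\in H^2(\T\times\R)$ decomposes uniquely as
\begin{equation}\label{split}
V=\phi(Y)z+\alpha^2w,\qquad w(\cdot,Y)\perp U',\qquad \phi=\la V,U'\ra/\la z,U'\ra .
\end{equation}
The following estimate is the heart of the paper.

\begin{proposition}\label{coercive}
For each sufficiently small $\alpha$ there is $C=C(\alpha)$ such that, for all $|\sigma|\le\frac12$ and $V\in H^2(\T\times\R)$, the number $Q=Q_\sigma(V)$ is nonnegative and
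\begin{equation}\label{key}
\sigma^4\|V\|^2\le CQ,\qquad
\|\phi'\|^2+\|w\|^2+\|V\|_{L^\infty}^2\le C\big(Q+Q^{1/2}\|V\|\big).
\end{equation}
\end{proposition}

We first express $Q_\sigma$ through the phase gradient. Put
\[
\gamma:=\alpha^2/k_1^2,\qquad \tau:=\sigma/\gamma,\qquad
\|w\|_\alpha^2:=\sum_{j+l\le2}\|(\alpha\partial_Y)^j\partial_\theta^lw\|^2 .
\]
For an arbitrary triple $(g(Y),\chi(Y),w(\theta,Y))$, define
\begin{align*}
R[a]&:=2(\chi+Pg)a_\theta+(g'+i\sigma\chi)a+2ga_Y,\\
\cF_\sigma(g,\chi,w)&:=\iint\Big(|R[z]+\cD_\sigma w|^2+2\re\big(R[\cD z]\,\bar w\big)-f'(W)|w|^2\Big)-2\int m\big(|g|^2+\gamma|\chi|^2\big).
\end{align*}
We write $\cF_\sigma(\cdot,\cdot)$ for the associated Hermitian form, linear in its first argument.

\begin{lemma}\label{identity}
For $\phi\in H^2(\R)$ and $w\in H^2(\T\times\R)$, we have $Q_\sigma(\phi z+\alpha^2w)=\alpha^4\cF_\sigma(\phi',i\tau\phi,w)$.
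\end{lemma}

\begin{proof}
By density we may take $\phi,w$ smooth with compact support. With $g=\phi'$ and $\chi=i\tau\phi$, the product rule gives $\cD_\sigma(\phi a)=\phi\cD a+\alpha^2R[a]$. Since $\cD^2z=f'(W)z$,
\[
-L_\sigma(\phi z)=\alpha^2\big(R[\cD z]+\cD_\sigma R[z]\big).
\]
Pairing with $\alpha^2w$ gives the cross terms. Pairing with $\phi z$ gives
\[
\alpha^4\|R[z]\|^2+\alpha^2\iint\bar\phi\,\big(zR[\cD z]+(\cD z)R[z]\big).
\]
The $\theta$-integral of the last bracket is $2\alpha^2((gm)'+i\sigma\chi m)$. An integration by parts in $Y$ completes the proof.
\end{proof}

The next lemma treats the linearization of the square in \eqref{smectic}.

\begin{lemma}\label{model}
Fix $\tau_1>0$. For $|\tau|\le\tau_1$ and $\phi\in H^2(\R)$, set
\[
b=\phi'(0)/P_0'(0),\qquad g=\phi'-bP_0',\qquad s=i\tau\phi+P_0g,\qquad F=g'+2\mu s .
\]
Then $\|s\|+\|g'\|+|\tau|(\|g\|+|b|)+\tau^2\|\phi\|\le C(\tau_1)\|F\|$.
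\end{lemma}

\begin{proof}
We have $F=\phi''+2\mu P_0\phi'+2i\mu\tau\phi$. The real and imaginary parts of $\int F\bar\phi$ give
\[
\|\phi'\|^2+\mu\int P_0'|\phi|^2\le\|F\|\|\phi\|,\qquad |\tau|\|\phi\|\le\|\phi'\|+\|F\|/(2\mu).
\]
Combining the two yields first $\tau^2\|\phi\|\lesssim\|F\|$, and then $|\tau|(\|\phi'\|+\|P_0'\phi\|)\lesssim\|F\|$. The function $\rho:=g+i\tau P_0\phi$ solves
\[
\rho'+2\mu P_0\rho=F-i\tau P_0'\phi+i\tau P_0\phi',\qquad \rho(0)=0 .
\]
The kernel of this initial value problem is $\cosh^2(\mu Y')/\cosh^2(\mu Y)\le4e^{-2\mu|Y-Y'|}$, for $Y'$ between $0$ and $Y$. So $\|\rho\|_{H^1}\lesssim\|F\|$ by Young's inequality. The claim now follows from
\[
g'=\rho'-i\tau(P_0\phi)',\qquad 2\mu s=F-g',\qquad \tau g=\tau\rho-i\tau^2P_0\phi,\qquad \tau bP_0'=\tau\phi'-\tau g .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{coercive}]
Decompose $V$ as in \eqref{split} and put $\chi=i\tau\phi$.

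\emph{(i) (The case $|\tau|\ge\tau_1$.)} Let $\cE_*^2:=\|\chi\|^2+\|\phi''\|^2+\|w\|_\alpha^2$. Then
\[
\|\phi'\|^2\le\|\phi\|\|\phi''\|\le\cE_*^2/\tau_1 .
\]
Lemma \ref{identity} also applies to straight stripes, with $(P,W,k_1,m)$ replaced by $(0,U,k,0)$. Call the resulting value $\cF^\flat$, for the same $\sigma,\phi,w$. Lemma \ref{flat} and Plancherel's theorem give $\cF^\flat\ge c\cE_*^2$.

By \eqref{coef}, $R[z]$ and $R[\cD z]$ differ in $L^2$ from their counterparts in $\cF^\flat$ by $O(\|\phi'\|+\alpha^2\cE_*)$. The function $\cD_\sigma w$ differs from its counterpart by $O(\alpha\cE_*)$, and the term containing $m$ is $O(\|\phi'\|^2+\alpha^2\cE_*^2)$. Hence, for $\tau_1\ge1$,
\[
\alpha^{-4}Q\ge\big(c-C\tau_1^{-1/2}-C\alpha\big)\cE_*^2,
\]
with $c,C$ independent of $\tau_1$ and $\alpha$. We fix $\tau_1$ large and take $\alpha$ small. Then $Q$ controls $\|\phi\|_{H^2}^2+\|w\|_{H^2}^2$, with a constant depending on $\alpha$, and \eqref{key} follows.

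\emph{(ii) (The case $|\tau|\le\tau_1$: removal of the translation mode.)} Set
\[
b:=\phi'(0)/P'(0),\qquad g:=\phi'-bP',\qquad s:=\chi+P_0g,\qquad \tilde w:=w-b\,\partial_YW_1,
\]
\[
\cE^2:=\|s\|^2+\|g'\|^2+\|\tilde w\|_\alpha^2+\tau^2\big(\|g\|^2+|b|^2\big)+\tau^4\|\phi\|^2 .
\]
Note that $\cE$ controls $\tau b$ but not $b$, and that $\tilde w\perp U'$. Since $g(0)=0$, we have $|g(Y)|\le|Y|^{1/2}\|g'\|$. Together with $\chi'=i\tau(g+bP')$, this gives
\begin{equation}\label{hardy}
\int\omega\big(|g|^2+|\chi|^2\big)+\|s'\|^2+\tau^2\|\chi\|^2\lesssim\cE^2 .
\end{equation}

Write $(\phi',\chi,w)=\bj+b\bt$, with $\bj:=(g,\chi,\tilde w)$ and $\bt:=(P',0,\partial_YW_1)$. The real triple $\bt$ is $O(\omega)$. It is the gradient data of the nonlocalized modulation
\[
\alpha^{-1}\bar u_y=Pz+\alpha^2\partial_YW_1,
\]
which $L_0$ annihilates. Polarizing Lemma \ref{identity} therefore gives $\cF_0((\phi_1',0,w_1),\bt)=0$ for all smooth compactly supported $\phi_1,w_1$. Such derivatives $\phi_1'$ are dense in $H^1(\R)$. Hence
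\begin{equation}\label{kernel}
\cF_0\big((g,0,\tilde w),\bt\big)=0,\qquad \cF_0(\bt)=0 .
\end{equation}
The polynomial $\sigma\mapsto\cF_\sigma(\bt)$ is even, because $\bt$ is real. So $\cF_\sigma(\bt)=O(\sigma^2)$. By \eqref{hardy} and \eqref{kernel},
\[
\cF_\sigma(\bj,\bt)=\cF_0(\bj,\bt)+O(|\sigma|\cE)=\int\chi\,n\,dY+O(|\sigma|\cE),
\]
where
\[
n:=2\big\la z_\theta,\;2PP'z_\theta+P''z+2P'z_Y+\cD\partial_YW_1\big\ra+2\big\la\cD z_\theta,\partial_YW_1\big\ra .
\]
The function $n$ is real and odd. By \eqref{profile} and \eqref{coef},
\[
n=4P_0P_0'\|U''\|^2+4\la AU'',\partial_YW_1^0\ra+O(\alpha\omega)=-\tfrac12B_0(\omega^2)'+O(\alpha\omega).
\]
Insert $\phi=\phi(0)+bP+\int_0^Yg$ in $2\re(\bar b\int\chi n)=2\re(i\tau\bar b\int\phi n)$. The first term drops out because $n$ is odd. The second drops out because $i\tau|b|^2\int Pn$ is purely imaginary. In the third we may replace $n$ by its leading part, at a cost $O(\alpha|\tau b|\|g'\|)$, and integrate by parts. Since $|\sigma b|=\gamma|\tau b|\lesssim\alpha^2\cE$, we obtain
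\begin{equation}\label{step2}
\alpha^{-4}Q=\cF_\sigma(\bj)+B_0\re\Big(i\tau\bar b\int\omega^2g\Big)+O(\alpha)\cE^2 .
\end{equation}

\emph{(iii) (Elimination of $\tilde w$.)} By \eqref{profile}, \eqref{coef} and \eqref{hardy}, the following hold in $L^2$ up to errors $O(\alpha\cE)$:
\[
R[z]=2sU''+g'U',\qquad R[\cD z]=2sAU''+g'AU',\qquad \cD_\sigma\tilde w=A_\alpha\tilde w .
\]
Also $\gamma\int|m||\chi|^2\lesssim\alpha^2\cE^2$. After these substitutions and $f'(W)\to f'(U)$, the double integral in $\cF_\sigma(\bj)$ has coefficients independent of $Y$. Take the unitary Fourier transform in $Y$, with variable $\kappa$ and $\eta=\alpha\kappa$, and complete the square in $\tilde w\perp U'$. There is no cross term between $s$ and $g'$, by parity in $\theta$. This gives
\[
\cF_\sigma(\bj)=\int\Big(B(\eta)|\hat s|^2+K(\eta)|\widehat{g'}|^2+\la H(0,\eta)\hat w_\sharp,\hat w_\sharp\ra\Big)d\kappa-\tfrac12B_0\int\omega^2|g|^2+O(\alpha)\cE^2,
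\]
where
\[
\hat w_\sharp:=\widehat{\tilde w}+2G(\eta)\big[\hat s\,(2A-\eta^2)U''+\widehat{g'}\,AU'\big].
\]
By Lemma \ref{symbols}, $\|\tilde w-w_\sharp\|_\alpha\lesssim\|s\|+\|g'\|$.

Put $F:=g'+2\mu s$. We have $|B(\eta)-B_0|+|K(\eta)-K_0|\lesssim\alpha|\kappa|$ and $\|s\|_{H^1}\lesssim\cE$. So, with errors $O(\alpha)\cE^2$, we may replace $B(\eta)$ by $B_0$, and $(K(\eta)-K_0)|\widehat{g'}|^2$ by $(K(\eta)-K_0)|\hat F|^2$. Lemma \ref{flat} then yields
\begin{equation}\label{step3}
\begin{aligned}
\cF_\sigma(\bj)\ge{}&B_0\|s\|^2+K_0\|g'\|^2-\tfrac12B_0\int\omega^2|g|^2\\
&+\int(K(\eta)-K_0)|\hat F|^2d\kappa+c\|w_\sharp\|_\alpha^2-C\alpha\cE^2 .
\end{aligned}
\end{equation}

\emph{(iv) (The perfect square.)} Integrating by parts and using $\chi'=i\tau(g+bP')$,
\[
\re\int s\,\overline{g'}=-\tfrac12\int P_0'|g|^2+\re\Big(i\tau\bar b\int P'g\Big).
\]
Since $4\mu^2K_0=B_0$ and $P'=\mu\omega^2+O(\alpha\omega)$, it follows that
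\[
K_0\|F\|^2=B_0\|s\|^2+K_0\|g'\|^2-\tfrac12B_0\int\omega^2|g|^2+B_0\re\Big(i\tau\bar b\int\omega^2g\Big)+O(\alpha)\cE^2 .
\]
Combining this with \eqref{step2} and \eqref{step3},
\[
\alpha^{-4}Q\ge\int K(\eta)|\hat F|^2d\kappa+c\|w_\sharp\|_\alpha^2-C\alpha\cE^2
\ge c'\big(\|F\|^2+\|w_\sharp\|_\alpha^2\big)-C\alpha\cE^2 .
\]
Now apply Lemma \ref{model} to $\phi+b(P_0-P)$. This function has the same $b$ and $g$, while $s$, $F$ and $\tau^2\phi$ change by $O(\alpha\cE)$ in $L^2$. Thus $\cE\lesssim\|F\|+\|w_\sharp\|_\alpha+\alpha\cE$. For small $\alpha$ we conclude that
\begin{equation}\label{QE}
Q\gtrsim\alpha^4\cE^2 .
\end{equation}

\emph{(v) (Proof of \eqref{key} for $|\tau|\le\tau_1$.)} Constants may now depend on $\alpha$. Since $\|w\|_{H^2}\lesssim\cE+|b|$, the first inequality follows from \eqref{QE}.

For the second, let $\phi_\pm:=\phi-b(P\mp1)$ on the half-lines $\R_\pm$. Then $\phi_\pm(0)=\phi(0)\pm b$, and
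\[
\phi_\pm'\pm i\tau\phi_\pm=(g\pm\chi)\mp i\tau b(P\mp1),\qquad g\pm\chi=\pm s+(1\mp P_0)g .
\]
By \eqref{hardy}, both expressions have norm $O(\cE)$ in $L^2(\R_\pm)$. Integrating the identity $(|\phi_\pm|^2)'=2\re\big(\bar\phi_\pm(\phi_\pm'\pm i\tau\phi_\pm)\big)$ from infinity gives
\[
\sup_{\R_\pm}|\phi_\pm|^2\lesssim\cE(\|\phi\|+|b|).
\]
As $2b=\phi_+(0)-\phi_-(0)$, we get $|b|^2+\|\phi\|_{L^\infty}^2\lesssim\cE^2+\cE\|\phi\|$. Also $\|g\|^2\lesssim\cE^2+\tau^2\|\phi\|^2\le\cE^2+\cE\|\phi\|$. We finish using $\phi'=g+bP'$, the bound $\|\phi\|\lesssim\|V\|$, the embedding $H^2(\T\times\R)\subset L^\infty$, and \eqref{QE}.
\end{proof}

In particular $L\le0$, which is the spectral assertion of Theorem \ref{main}.

\section{Linear decay estimates}\label{s:lin}

Through Section \ref{s:stab}, $\alpha$ is fixed and constants may depend on it. For $V\in L^2(\R^2)$, let $\phi_\sigma,w_\sigma$ be the components \eqref{split} of $V_\sigma$. Fix a real mollifier $\varrho\in C_c^\infty(\R)$ of integral one, and set
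\[
(\cP V)(x,y):=\frac1{k_1}\int_{-1/2}^{1/2}e^{i\sigma k_1x}(\varrho*\phi_\sigma)(\alpha y)\,d\sigma,\qquad
\cR V:=V-(\cP V)\bar u_x .
\]
The operator $\cP$ preserves real functions and is bounded from $L^2$ to every $H^j$. Since $\bar u_x=k_1z$, we have $(\cR V)_\sigma=\alpha^2w_\sigma+(\phi_\sigma-\varrho*\phi_\sigma)z$. Hence, for each $j$,
\begin{equation}\label{PR}
\|\cR V\|^2+\|\nabla\cP V\|_{H^j}^2\lesssim\int\big(\|w_\sigma\|^2+\|\phi_\sigma'\|^2+\sigma^2\|V_\sigma\|^2\big)\,d\sigma .
\end{equation}

\begin{proposition}\label{linear}
For $t>0$ and $V\in L^1\cap L^2(\R^2)$,
\begin{align*}
\|e^{tL}V\|&\lesssim(1+t)^{-3/8}\|V\|_{L^1\cap L^2},\\
\|\cR e^{tL}V\|+\|\nabla\cP e^{tL}V\|_{H^5}&\lesssim(1+t)^{-5/8}\|V\|_{L^1\cap L^2},\\
\|e^{tL}V\|_{L^\infty}&\lesssim t^{-1/2}(1+t)^{-1/4}\|V\|_{L^1\cap L^2}.
\end{align*}
\end{proposition}

\begin{proof}
By \eqref{key}, $L_\sigma\le-c\sigma^4$. The spectral theorem gives
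\[
\|e^{tL_\sigma}V_\sigma\|\le e^{-c\sigma^4t}\|V_\sigma\|,\qquad
Q_\sigma(e^{tL_\sigma}V_\sigma)\le t^{-1}e^{-c\sigma^4t}\|V_\sigma\|^2 .
\]
By \eqref{key} again,
\[
\|e^{tL_\sigma}V_\sigma\|_{L^\infty}\lesssim(t^{-1/2}+t^{-1/4})e^{-c\sigma^4t/2}\|V_\sigma\| .
\]
Inserting this in \eqref{bloch} and using the Cauchy--Schwarz inequality,
\[
\|e^{tL}\|_{L^2\to L^\infty}\lesssim t^{-1/2}(1+t)^{1/8}.
\]
As $L$ is self-adjoint, the same bound holds from $L^1$ to $L^2$. Similarly, \eqref{key} and \eqref{PR} give, for $t\ge1$,
\[
\|\cR e^{tL}V\|+\|\nabla\cP e^{tL}V\|_{H^5}\lesssim t^{-1/4}\|V\| .
\]
For $t\ge2$ the claims follow by writing $e^{tL}=e^{tL/2}e^{tL/2}$. For $t\le2$ they follow from $\|e^{tL}\|_{L^2\to L^2}\le1$ and the $L^2\to L^\infty$ bound.
\end{proof}

\section{Nonlinear perturbation equations}\label{s:pert}

For $u=\bar u+\tilde v$, a term quadratic in $\tilde v$ decays in $L^1$ only like $t^{-3/4}$, which is not integrable. As in \cite{JZ,JNRZ}, we therefore introduce
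\[
\Phi(x,y):=(x-\psi,y),\qquad v:=u\circ\Phi-\bar u,\qquad V:=v+\psi\bar u_x .
\]
We determine $\psi$ at each time by the relation $\psi=\cP V$. Then $v=\cR V$.

\begin{lemma}\label{phase}
There is $\delta\in(0,1)$ such that, for $\|\tilde v\|_{H^{24}}\le\delta$, the equation $\psi=\cP V$ has a unique small solution $\psi\in H^3$. It is a $C^1$ function of $\tilde v\in H^3$, and for each $j$,
\[
\|\psi\|_{H^j}\lesssim\|V\|\sim\|\tilde v\|,\qquad
\|v\|_{H^{24}}\lesssim\|\tilde v\|_{H^{24}},\qquad
|V-\tilde v\circ\Phi|\lesssim\psi^2 .
\]
\end{lemma}

\begin{proof}
For $\|\psi\|_{H^3}\le C\delta$, the map $\Phi$ is a diffeomorphism with Jacobian close to one, and
\[
V=\tilde v\circ\Phi+(\bar u\circ\Phi-\bar u+\psi\bar u_x).
\]
The bracket is $O(\psi^2)$. The map $(\tilde v,\psi)\mapsto V$ is $C^1$ from $H^3\times H^3$ to $L^2$. Its derivative in $\psi$ is multiplication by $\bar u_x-u_x\circ\Phi$, which is $O(\delta)$ in $L^\infty$. So $\psi\mapsto\cP V$ is a contraction of the ball $\|\psi\|_{H^3}\le C\delta$, for suitable $C$ and small $\delta$. The estimates follow from the displayed formula, the boundedness of $\cP:L^2\to H^j$, and the chain rule.
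\end{proof}

\begin{lemma}\label{equation}
Let $u$ solve \eqref{sh} with $\|\tilde v(t)\|_{H^{24}}\le\delta$. If $\delta$ is small enough, then
\begin{equation}\label{Veq}
(\partial_t-L)V=\cN,\qquad
\|\cN\|_{L^1\cap L^2}\lesssim\big(\|v\|_{H^6}+\|\nabla\psi\|_{H^5}\big)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Under composition with $\Phi$, the derivatives $\partial_x$ and $\partial_y$ become
\[
\partial_1=(1-\psi_x)^{-1}\partial_x,\qquad \partial_2=\partial_y+\psi_y\partial_1 .
\]
Thus
\[
v_t+\psi_t\,\partial_1(\bar u+v)=\cG(v,\psi):=-(1+\partial_1^2+\partial_2^2)^2(\bar u+v)+f(\bar u+v).
\]
Here $\cG$ is a smooth function of the derivatives of $v$ and of $\nabla\psi$, up to orders four and three respectively. It does not involve $\psi$ itself, and $\cG(0,0)=0$. Its linear part in $v$ is $Lv$. Since $\bar u$ is stationary, $\cG(\bar u\circ\Phi-\bar u,\psi)=0$ for every small $\psi$. Linearizing this identity shows that the linear part in $\psi$ is $L(\psi\bar u_x)$. We obtain the equation in \eqref{Veq} with
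\[
\cN=\cG-LV-\psi_t\,\frac{v_x+\psi_x\bar u_x}{1-\psi_x}.
\]
Let $Z:=\|v\|_{H^6}+\|\nabla\psi\|_{H^5}$, so that $Z\lesssim\delta$. Taylor's formula and Sobolev embedding give
\[
\|LV\|\lesssim Z,\qquad \|\cN\|_{L^1\cap L^2}\lesssim Z(Z+\|\psi_t\|).
\]
Finally $\psi_t=\cP(LV+\cN)$, so $\|\psi_t\|\lesssim Z+Z\|\psi_t\|$. For small $\delta$ this gives $\|\psi_t\|\lesssim Z$.
\end{proof}

\section{Nonlinear damping estimate}\label{s:damp}

Equation \eqref{Veq} loses derivatives. We recover them by a damping estimate as in \cite{JZ,JNRZ}, which here can be applied to the unmodulated perturbation.

\begin{lemma}\label{damping}
If $\|\tilde v(t)\|_{H^{24}}\le1$ on $[0,t_*]$, then on this interval
\[
\|\tilde v(t)\|_{H^{24}}^2\le e^{-t}\|\tilde v(0)\|_{H^{24}}^2+C\int_0^te^{-(t-t')}\|\tilde v(t')\|^2\,dt',
\]
with $C$ independent of $t_*$.
\end{lemma}

\begin{proof}
We have $\tilde v_t=-(1+\Delta)^2\tilde v+f(\bar u+\tilde v)-f(\bar u)$. Moser's inequality and interpolation give
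\[
\frac d{dt}\|\tilde v\|_{H^{24}}^2\le-2\|(1+\Delta)\tilde v\|_{H^{24}}^2+C\|\tilde v\|_{H^{24}}^2\le-\|\tilde v\|_{H^{24}}^2+C'\|\tilde v\|^2 .
\]
Now apply Gronwall's inequality.
\end{proof}

\section{Nonlinear stability}\label{s:stab}

For small $E_0$, standard semilinear parabolic theory gives a solution on $[0,1]$ with $\|\tilde v(t)\|_{L^1\cap L^\infty}\lesssim E_0$ and $\|\tilde v(1)\|_{L^1\cap H^{24}}\lesssim E_0$. We move the origin of time to $t=1$. By Lemma \ref{phase}, $\|V(0)\|_{L^1\cap L^2}\lesssim E_0$.

Let $t_*$ be the supremum of the times up to which the solution exists with $\|\tilde v\|_{H^{24}}\le\delta$. For $t<t_*$, define the continuous function
\[
\zeta(t):=\sup_{0\le t'\le t}\Big[(1+t')^{3/8}\|V(t')\|+(1+t')^{5/8}\big(\|v(t')\|+\|\nabla\psi(t')\|_{H^5}\big)\Big].
\]

\begin{lemma}\label{claim}
For $t<t_*$ we have $\zeta(t)\le C\big(E_0+(E_0+\zeta(t))^2\big)$, with $C$ independent of $t_*$.
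\end{lemma}

\begin{proof}
Lemmas \ref{phase} and \ref{damping} give
\begin{equation}\label{high}
\|v(t)\|_{H^{24}}\lesssim\|\tilde v(t)\|_{H^{24}}\lesssim(E_0+\zeta(t))(1+t)^{-3/8}.
\end{equation}
Hence $\|v\|_{H^6}\lesssim\|v\|^{3/4}\|v\|_{H^{24}}^{1/4}\lesssim(E_0+\zeta(t))(1+t)^{-9/16}$. By \eqref{Veq},
\begin{equation}\label{Nbound}
\|\cN(t)\|_{L^1\cap L^2}\lesssim(E_0+\zeta(t))^2(1+t)^{-9/8}.
\end{equation}
Now use Duhamel's formula
\begin{equation}\label{duhamel}
V(t)=e^{tL}V(0)+\int_0^te^{(t-t')L}\cN(t')\,dt',
\end{equation}
together with $v=\cR V$, $\psi=\cP V$ and Proposition \ref{linear}. The claim follows because
\[
\int_0^t(1+t-t')^{-a}(1+t')^{-9/8}\,dt'\lesssim(1+t)^{-a}\qquad\text{for }a=\tfrac38,\ \tfrac58 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Existence and spectral stability were shown in Sections \ref{s:exist} and \ref{s:mod}. Since $\zeta(0)\lesssim E_0$, Lemma \ref{claim} and continuity give $\zeta(t)\lesssim E_0$ on $[0,t_*)$, provided $E_0$ is small. By \eqref{high} we then have $\|\tilde v\|_{H^{24}}\le\delta/2$ on $[0,t_*)$, so $t_*=\infty$. This proves \eqref{moddecay}, and \eqref{decay} for $p=2$.

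For $t\ge1$, the last estimate of Proposition \ref{linear}, \eqref{Nbound} and \eqref{duhamel} give
\[
\|V(t)\|_{L^\infty}\lesssim E_0t^{-3/4}+E_0^2\int_0^t(t-t')^{-1/2}(1+t-t')^{-1/4}(1+t')^{-9/8}dt'\lesssim E_0t^{-3/4}.
\]
By Lemma \ref{phase}, $\|\tilde v\|_{L^\infty}\lesssim\|V\|_{L^\infty}+\|V\|^2\lesssim E_0t^{-3/4}$. For $t\le1$ we use \eqref{high}. This is \eqref{decay} for $p=\infty$, and the other cases follow by interpolation.
\end{proof}

\section{Stripes near onset}\label{s:onset}

\begin{proof}[Proof of Theorem \ref{onset}]
\emph{(i) (Proof of (H2) and (D3).)} Set
\[
U=a(\cos\theta+a^2U_1),\qquad r=a^2r_1,\qquad k^2=1-a^4\nu,
\]
with $U_1$ in the closed span in $H^4(\T)$ of $\cos n\theta$, $n\ge3$ odd. The stripe equation and (D3) become
\[
(A^2-a^2r_1)U_1+(a^6\nu^2-r_1)\cos\theta+(\cos\theta+a^2U_1)^3=0,\qquad
\pi\nu+\la AU_1',U_1'\ra=0 .
\]
At $a=0$ these are solved by $r_1=\frac34$, $U_1=-\frac1{256}\cos3\theta$ and the corresponding $\nu$. The derivative in $(U_1,r_1,\nu)$ there is triangular and invertible. The implicit function theorem gives a branch, smooth in $a^2$, that covers all small $r>0$. Along it,
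\[
k^2=1+O(r^2),\qquad -f'(U)=r(1+2\cos2\theta)+O(r^2),\qquad \|AU'\|_{H^1}\lesssim ar .
\]

\emph{(ii) (Proof of (D1).)} Write $H=H(\sigma,\eta)$. Let $V_n$ be the Fourier coefficients of $V$, normalized so that $\|V\|^2=\sum|V_n|^2$, and put $d_n:=(1-k^2(n+\sigma)^2-\eta^2)^2$. For $|n|\ge2$ we have $d_n\ge1$. Every pair $(n,n+2)$ other than $(-1,1)$ contains such an index. So Young's inequality gives
\begin{equation}\label{modes}
\la HV,V\ra\ge\sum_\pm d_{\pm1}|V_{\pm1}|^2+r|V_1+V_{-1}|^2+r|V_0|^2+\tfrac12\sum_{|n|\ge2}|V_n|^2-Cr^2\|V\|^2 .
\end{equation}
If $w\perp U'$, then $|w_1-w_{-1}|\lesssim r\|w\|$. Hence $\la Hw,w\ra\ge\frac r2\|w\|^2$ for all $(\sigma,\eta)$. This proves (D1).

\emph{(iii) (Proof of (D2).)} Put $\ell^2:=\sigma^2+\eta^4$. Suppose first that $\ell^2\le r^{3/2}$. The identities \eqref{HU}, which use only (H2) and (D3), give
\[
\la HU',U'\ra\gtrsim a^2\ell^2,\qquad \|HU'\|\lesssim a(r\ell+\ell^2).
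\]
For $V=\phi U'+w$ with $w\perp U'$, it follows that
\[
\la HV,V\ra\ge\big(c-Cr-C\ell^2/r\big)a^2\ell^2|\phi|^2+\tfrac r4\|w\|^2\gtrsim\ell^2\|V\|^2 .
\]
Suppose next that $\ell^2\ge r^{3/2}$. Then
\[
d_1+d_{-1}=2(k^2\sigma^2+\eta^2+k^2-1)^2+8k^4\sigma^2\gtrsim r^{3/2},
\]
and \eqref{modes} gives $H\ge cr^{3/2}-Cr^2>0$. Since also $H\ge\eta^4/2$ for large $|\eta|$, condition (D2) holds with a constant depending on $r$.
\end{proof}

\end{document}
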